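# The overlap in vector spin glasses: uniqueness of the Parisi path, ultrametricity without perturbation, and temperature chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** H.-B. Chen showed that in convex vector spin glasses with self-overlap correction, the self-overlap converges without any perturbation of the Hamiltonian. We treat the overlap between replicas. Our results cover the Potts, XY and Heisenberg models, arbitrary bounded spins with nondegenerate pair couplings and uniformly convex covariance, and all Ising mixtures, including odd ones. In these models the Parisi formula has a unique minimizer, the unperturbed Gibbs measure satisfies the Ghirlanda–Guerra identities, and the overlaps converge, modulo an explicit group, to a Ruelle cascade. We also prove temperature chaos for all Ising mixtures at zero field.

## 1. Introduction

### 1.1 The model

Let $P_1$ be a probability measure on the unit ball of $\mathbb R^D$ whose support spans $\mathbb R^D$ and is not a single point. Let $K$ be the convex hull of the support, and let $P_N=P_1^{\otimes N}$. A configuration is a matrix $\sigma=(\sigma_1,\dots,\sigma_N)\in\mathbb R^{D\times N}$. The dot and $|\cdot|$ denote the entrywise inner product and norm.

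A *mixture* is a function $\xi(A)=\sum_{p\ge2}C_p\cdot A^{\otimes p}$ on $\mathbb R^{D\times D}$, where each $C_p$ is positive semidefinite and $\sum_p\|C_p\|t^p<\infty$ for all $t>0$. Its Hamiltonian is
$$H(\sigma)=\sum_pN^{-(p-1)/2}\sum_{i_1,\dots,i_p}\mathsf J_{i_1\dots i_p}\cdot(\sigma_{i_1}\otimes\dots\otimes\sigma_{i_p}),$$
with independent couplings $\mathsf J_{i_1\dots i_p}\sim\mathcal N(0,C_p)$. Thus $\mathbb EH(\sigma)H(\sigma')=N\xi(\sigma\sigma'^\top/N)$.

For a centered Gaussian field $X$, write $\widehat X=X-\frac12\operatorname{Var}X$. As in [C], the Gibbs measure with self-overlap correction is
$$dG=Z^{-1}e^{\widehat H}\,dP_N .$$
External fields are absorbed in $P_1$. For Ising spins the correction is constant, so $G$ is the usual Gibbs measure. We write $\langle\cdot\rangle$ for the average over independent samples $\sigma^l$ from $G$, and $R_{l,l'}=\sigma^l(\sigma^{l'})^\top/N$.

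A *path* is a left-continuous increasing map from $[0,1]$ to the cone $\mathbf S^D_+$ of positive semidefinite matrices. We identify paths that agree almost everywhere. Let $\mathfrak R$ be the Ruelle cascade whose overlap $\alpha\wedge\alpha'$ is uniform on $[0,1]$. For a path $q$, let $w^q(\alpha)$ be the centered $\mathbb R^D$-valued Gaussian field with covariance $q(\alpha\wedge\alpha')$. With $\theta_\xi(A)=A\cdot\nabla\xi(A)-\xi(A)$, set
$$\mathcal C(q)=\mathbb E\log\iint e^{w^q(\alpha)\cdot\tau-\frac12\tau\cdot q(1)\tau}\,dP_1(\tau)\,d\mathfrak R(\alpha),\qquad \mathcal P(\pi)=\mathcal C(\nabla\xi\circ\pi)+\frac12\int_0^1\theta_\xi(\pi).$$
If $\xi$ is convex on $\mathbf S_+^D$, the Parisi formula states that $N^{-1}\mathbb E\log Z\to\inf\mathcal P$.

### 1.2 Previous results

Parisi's theory predicts that the minimizer of $\mathcal P$ is unique and describes the overlaps.

*Uniqueness.* For Ising spins this is due to Auffinger and Chen [AC1]. For $D\ge2$, Chen, Issa and Mourrat proved it for convex multi-species models [CIM2] and for models enriched by a strictly increasing cascade field [CIM1]. For the balanced Potts model, Bates and Sohn [BS] reduced the infimum to color-symmetric paths. Issa [I] studied uniqueness among permutation-invariant paths.

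*Overlaps.* Panchenko [P2] proved that the Ghirlanda–Guerra identities imply ultrametricity. Classically, these identities require either a perturbation or a "generic" mixture with infinitely many terms [P1, Chapter 3]. For enriched models, see [CM, EK]. Chen [C] removed the perturbation for the self-overlap $R_{1,1}$. Recently, Aronow and Lopatto [AL] established the full identities and determined the overlap array for mixed even $p$-spin models, including the Sherrington–Kirkpatrick (SK) model.

*Chaos.* Panchenko [P4] proved temperature chaos for generic even Ising mixtures.

### 1.3 Results

Throughout we assume
$$\xi=\kappa\,\xi_*+\xi_0,\qquad \kappa>0,\qquad \xi_0\text{ a mixture (possibly zero) that is convex on }\mathbf S_+^D,$$
and that we are in one of the following cases.

| Case | $\xi_*(A)$ | Spins | Group $\Gamma$ |
|---|---|---|---|
| (a) | $\frac12(\lvert A\rvert^2+(\operatorname{tr}A)^2)$ | arbitrary | $\{\pm I\}$ |
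| (b) XY, Heisenberg | $\lvert A\rvert^2$ | the support contains the unit sphere | $O(D)$ |
| (c) Potts | $\lvert A\rvert^2$ | the support is $\{e_1,\dots,e_D\}$ | permutation matrices |
| (d) Ising | $A^p$, $p\ge2$ | $D=1$, $P_1(\pm1)\propto e^{\pm h}$ | $\{\pm1\}$ if $\xi$ is even and $h=0$; otherwise $\{1\}$ |
| (e) | $\lvert A\rvert^2$ | $0\in\operatorname{int}K$, and opposite faces of $K$ never contain parallel segments | not needed |

Case (a) holds whenever $C_2$ is positive definite and $\xi$ is uniformly convex on $\mathbf S^D_+$. Case (d) covers every nonzero Ising mixture; we choose $p$ odd whenever $\xi$ has an odd term. The face condition in (e) holds if $K$ is strictly convex or is a polytope with generic vertices. We call $f$ *invariant* if $f(\gamma A)=f(A)$ for all $\gamma\in\Gamma$.

**Theorem 1.** *In cases (a)–(e), $\mathcal P$ has a unique minimizer $\pi$. In cases (a)–(d), the following hold as $N\to\infty$.*

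1. *For every continuous invariant $f$, every $n\ge1$, and all uniformly bounded deterministic functions $F=F_N(\sigma^1,\dots,\sigma^n)$,*
$$n\,\mathbb E\langle Ff(R_{n+1,1})\rangle-\mathbb E\langle F\rangle\int_0^1f(\pi)-\sum_{l=2}^n\mathbb E\langle Ff(R_{l,1})\rangle\to0.\tag{1}$$
2. *For every continuous invariant vector-valued $f$, the array $(f(R_{l,l'}))_{l\ne l'}$ under $\mathbb E\langle\cdot\rangle$ converges in law to $(f(\pi(\alpha^l\wedge\alpha^{l'})))_{l\neq l'}$, where the $\alpha^l$ are sampled from $\mathfrak R$.*

*Both statements remain true if $P_N$ is replaced by deterministic measures $\nu_N\le e^{o(N)}P_N$ such that $N^{-1}\log\int e^{\widehat H}d\nu_N\to\inf\mathcal P$ in probability.*

In particular, the matrices $(R_{l,l'}^\top R_{l,l'})^{1/2}$ converge jointly to $\pi(\alpha^l\wedge\alpha^{l'})$, and the array $|R_{l,l'}|$ is asymptotically ultrametric. Convexity of $\xi$ alone would not suffice: a pair of independent low-temperature SK models is a convex model with $D=2$ that is not ultrametric.

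To treat models without correction, let $\mathsf p(X)$ be the limit free energy when $P_1$ is replaced by $e^{\tau\cdot X\tau}dP_1(\tau)$, for $X$ symmetric. Let $\mathsf p^*$ be its Legendre transform. Panchenko's formula [P3] for the uncorrected free energy reads $\max_z\{\frac12\xi(z)-\mathsf p^*(z)\}$; see [C, Section 3].

**Corollary 2.**

1. *In cases (b) and (c), let $\xi(A)=\kappa|A|^2$ and let $P_1$ be uniform on the sphere or on the basis. Then, for a scalar path $q$,*
$$\pi=qI\quad\text{in case (b)},\qquad \pi=q\Big(I-\frac{\mathbf 1\mathbf 1^\top}D\Big)+\frac{\mathbf 1\mathbf 1^\top}{D^2}\quad\text{in case (c)}.$$
*Moreover $R_{1,2}$ converges in law to $\gamma\pi(U)$, where $\gamma\in\Gamma$ and $U\in[0,1]$ are independent and uniform.*
2. *Theorem 1 and part 1 also hold for the balanced Potts model, which has no correction and exactly $N/D$ spins of each color.*
3. *In cases (a)–(d), suppose Panchenko's formula has a unique maximizer $z$. Then the uncorrected Gibbs measure $\propto e^HdP_N$ satisfies both limit statements of Theorem 1. Here $\pi$ is the minimizer for the spin distribution $\propto e^{\tau\cdot\nabla\xi(z)\tau/2}dP_1(\tau)$.*

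**Theorem 3 (temperature chaos).** *Consider any nonzero Ising mixture with $h=0$. Let $\sigma$ and $\rho$ be sampled independently from the Gibbs measures of $\beta_1H$ and $\beta_2H$, where $\beta_1\neq\beta_2$ are positive. Then $\sigma\cdot\rho/N\to0$ in probability.*

**What is new.** To our knowledge, uniqueness among all matrix paths and the unperturbed overlap limit are new for non-generic models with $D\ge2$, including the classical Potts and Heisenberg interactions. The overlap limit and chaos are also new for Ising mixtures with odd terms, such as the pure 3-spin model. Both theorems include the SK model, but in view of [AL] we make no priority claim for even Ising mixtures. We do not treat every convex vector model, nor uncorrected models with several maximizers.

**Idea.** The argument of [C], following [P1, Section 3.7], perturbs the Hamiltonian with both signs and uses that the Parisi formula is an infimum. It does not reach $f(R_{2,1})$, because an absent interaction can only be added with positive variance.

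We use the sites where a small part of the disorder is very large in a direction chosen by the first replica. At those sites the spins of a second replica solve a linear optimization problem over $K$. Iterating this, we write $f(R_{2,1})$ as a *linear* functional of the second replica's interaction tensor. The covariance can then be perturbed by $\varepsilon f(R)$ with either sign of $\varepsilon$.

### 1.4 Results we use

Besides Gaussian concentration, comparison and integration by parts, we use the following facts.

**(F1) Enriched Parisi formula** [CM, Proposition 8.1]. Let $\xi'$ be a mixture convex on $\mathbf S^D_+$, with Hamiltonian $H'$. Let $q$ be a path and $W(\sigma,\alpha)=\sum_iw_i^q(\alpha)\cdot\sigma_i$, with independent copies $w_i^q$. Then
$$\lim_N\frac1N\mathbb E\log\iint e^{\widehat{H'}+\widehat W}dP_N\,d\mathfrak R=\inf_\pi\Big\{\mathcal C(q+\nabla\xi'\circ\pi)+\frac12\int_0^1\theta_{\xi'}(\pi)\Big\}.$$

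**(F2) Self-overlap** [C, Theorem 1.1]. The convex function $\mathsf p$ is differentiable, and in the model tilted by $X$ we have $R_{1,1}\to\nabla\mathsf p(X)$ in probability. The infimum of $\mathcal P$ may be restricted to paths with $\pi(1)=\nabla \mathsf p(0)$. Since $\mathcal P$ is $L^1$-continuous on bounded sets [C, Section 3.2], a minimizer exists by Helly's theorem.

**(F3) Cascade invariance** [P1, Theorem 4.4], [CM, Proposition 4.8]. For any fixed probability measure $m$ on configurations, $\alpha^1\wedge\alpha^2$ is uniform under the averaged two-replica law of the measure $\propto e^{\widehat W}dm\,d\mathfrak R$.

**(F4) Ultrametricity** [P2], [P1, Section 2.4]. A bounded, weakly exchangeable, positive semidefinite array whose off-diagonal entries satisfy the Ghirlanda–Guerra identities is ultrametric. The law of these entries is determined by the law of one of them. Bounded nonnegative increasing functions of $(\alpha^l\wedge\alpha^{l'})$ are such arrays.

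**(F5) Talagrand's positivity principle** [P1, Section 3.3]. There are centered Gaussian fields $Y_N$ on $\{\pm1\}^N$, depending on auxiliary random parameters and with constant variance uniformly $o(N)$, with the following property. For each $\delta>0$, the averaged probability of $\{R_{1,2}\le-\delta\}$ under the measure $\propto e^{Y_N}dm$ tends to zero, uniformly over probability measures $m$.

**(F6) Support at zero field** [AC2, Theorem 1]. For Ising mixtures with $h=0$, the minimizer satisfies $\pi(0+)=0$.

## 2. Layers and readouts

Constants $c,C>0$ never depend on $N$. Define a linear map $\psi(\sigma)$ from $\mathbb R^D$ to a Euclidean space $\mathsf E_N$ by
$$\psi(\sigma)\tau=\begin{cases}(\sigma^\top\tau,\ \tau\otimes\sigma)/\sqrt{2N}&\text{in case (a)},\\ \sigma^\top\tau/\sqrt N&\text{in cases (b), (c), (e)},\\ \tau\,(\sigma/\sqrt N)^{\otimes(p-1)}&\text{in case (d)}.\end{cases}$$
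Put $\phi(\sigma)=N^{-1/2}(\psi(\sigma)\sigma_i)_{i\le N}\in\mathsf E_N^N$. Then $\phi(\sigma^1)\cdot\phi(\sigma^2)=\xi_*(R_{1,2})$. We may therefore realize $H$ as
$$H(\sigma)=H^0(\sigma)+\sum_{\ell\ge1}b_\ell\sum_{i=1}^Ng_i^\ell\cdot\psi(\sigma)\sigma_i,\qquad b_\ell^2=\kappa2^{-\ell}.$$
Here $H^0$ is the Hamiltonian of $\xi_0$, and the $g_i^\ell$ are independent standard Gaussian vectors in $\mathsf E_N$. We call $g^\ell=(g_i^\ell)_i$ the $\ell$-th *layer*. The vector $g_i^\ell$ lists the couplings of this layer whose first index is $i$.

The map $v\mapsto v^{\otimes p}$ is $p$-Lipschitz on the unit ball. Hence, for spins in the unit ball,
$$\|\psi(\sigma)\|\le1,\qquad\|\psi(\sigma)-\psi(\sigma')\|\le\frac{C|\sigma-\sigma'|}{\sqrt N},\qquad\mathbb E(H(\sigma)-H(\sigma'))^2\le C|\sigma-\sigma'|^2.\tag{2}$$

Fix a finite set $\mathcal T\subset(0,\infty)$; it is $\{1\}$ except in Section 7. Let $G_\beta\propto e^{\widehat{\beta H}}P_N$. Under the law $\mathbb P$, we sample the disorder and an independent uniform $\beta\in\mathcal T$, and then sample $(\sigma,\rho)$ from $G\otimes G_\beta$. Write
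$$R=\rho\sigma^\top/N.$$
An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $e^{-cN}$ for all large $N$.

A *probe* is a measurable vector-valued function of $\sigma$ and of finitely many layers. Its norm and the set of layers it uses must be bounded independently of $N$. It may not depend on $\rho$ or $\beta$. We use probes to define two linear spaces of $\mathbb R^D$-valued quantities:

- a *spin readout* is $y=\rho u/\sqrt N$, for a probe $u\in\mathbb R^N$;
- a *field readout* is $w=\psi(\rho)^\top a$, for a probe $a\in\mathsf E_N$.

For instance, $Rv$ is a spin readout for every $v\in\mathbb R^D$. The probe $V=(u_ia)_{i\le N}$ satisfies
$$V\cdot\phi(\rho)=w\cdot y.\tag{3}$$
In cases (b), (c) and (e), the two kinds of readout coincide. In case (a), $By$ is a field readout for every spin readout $y$ and every fixed matrix $B$. In case (d), a product of $p-1$ spin readouts is a field readout.

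**Lemma 4.** *Let $m$ be a probability measure, $X$ a centered Gaussian field with variance at most $v$, and $m_X\propto e^{\widehat X}m$. For every set $B$ of pairs,*
$$e^{-v}m^{\otimes2}(B)\le\mathbb E\,m_X^{\otimes2}(B)\le e^{9v}m^{\otimes2}(B).$$

*Proof.* The density is $\exp(\widehat X(\sigma^1)+\widehat X(\sigma^2)-2\log\int e^{\widehat X}dm)$. Since $\mathbb E\log\int e^{\widehat X}dm\le0$, the exponent has mean at least $-v$, and Jensen's inequality gives the lower bound. The exponent is also at most $\widehat X(\sigma^1)+\widehat X(\sigma^2)-2\int\widehat X\,dm$. This variable is Gaussian, with mean at most $v$ and variance at most $16v$. ∎

## 3. Sites with a large field

For $S\subset\{1,\dots,N\}$, let $\rho^{(S)}$ be $\rho$ with the spins in $S$ set to zero. The field $H_S(\rho)=H(\rho)-H(\rho^{(S)})$ involves exactly the couplings with an index in $S$. Its variance is at most $C|S|$ by (2).

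Let $a\in\mathsf E_N$ be a probe with $|a|=1$. Choose a layer $\ell$ that it does not use, and write $b=b_\ell$ and $g_i=g_i^\ell$. For $x\ge2$, set
$$J=\{i:g_i\cdot a\in[x,x+1]\},\qquad w=\psi(\rho)^\top a,\qquad w_S=\psi(\rho^{(S)})^\top a.$$
Let $\omega_x$ be the standard Gaussian measure of $[x,x+1]$. If $|S|\le N\omega_x$, then $|w_S-w|\le C\sqrt{\omega_x}$.

**Lemma 5.**

1. *There is $C_0\geq1$ such that, for each $x\ge2$, w.o.p. $|J|\ge N\omega_xe^{-C_0x}$.*
2. *Fix $L,\delta>0$ and let $x$ be large enough. Then w.o.p. every $S\subset J$ with $N\omega_xe^{-Lx}\le|S|\le N\omega_x$ satisfies*
$$\sup_{\tilde\rho}\Big|H_S(\tilde\rho)-bx\sum_{i\in S}w_S\cdot\tilde\rho_i\Big|\le\delta x|S|.\tag{4}$$
*The supremum is over configurations with spins in the unit ball that agree with $\rho$ outside $S$.*

*Proof.* (1) The joint law of the disorder and $\sigma$ has density $\exp(\widehat H(\sigma)-\log Z)$ with respect to the product of the Gaussian law and $P_N$. The exponent is $2b$-Lipschitz in $g_i$.

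Condition on $\sigma$, on all the disorder except $g_i$, and on the component of $g_i$ orthogonal to $a$. Then $g_i\cdot a$ has a standard Gaussian law tilted by the exponential of a $2b$-Lipschitz function. With $\mathsf z$ standard Gaussian, the conditional probability that $i\in J$ is therefore at least
$$\omega_xe^{-2b(x+1)}/\mathbb Ee^{2b|\mathsf z|}\ge2\omega_xe^{-C_0x}.$$
The conditioning determines all the other events $\{j\in J\}$. So $|J|$ stochastically dominates a binomial variable with this success probability, and Chernoff's bound applies.

(2) Fix a deterministic set $S$ whose size $k$ is in the stated range. Define $\mathbb P_S$ like $\mathbb P$, but sample $\sigma$ and $\rho$ using $H-H_S$ in place of $H$. Under $\mathbb P_S$, the couplings with an index in $S$ are independent of $(\beta,\sigma,\rho)$ and of the other couplings.

As in Lemma 4, Jensen's inequality gives $d\mathbb P/d\mathbb P_S\le e^Y$, where $Y$ is conditionally Gaussian with mean and variance at most $Ck$. By Hölder's inequality with exponent $x$, every event $B$ satisfies
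$$\mathbb P(B)\le e^{Cxk}\,\mathbb P_S(B)^{1-1/x}.\tag{5}$$

Put $t_i=g_i\cdot a$ for $i\in S$, and write
$$H_S(\tilde\rho)=b\sum_{i\in S}t_i\,a\cdot\psi(\tilde\rho)\tilde\rho_i+H_S^\perp(\tilde\rho).$$
Here $H_S^\perp$ is $H_S$ with $g_i$ replaced by $g_i-t_ia$ for $i\in S$. The probe $a$ does not use layer $\ell$. Hence, under $\mathbb P_S$, the $t_i$ are independent standard Gaussians, and they are independent of $(\sigma,\rho,H_S^\perp)$.

By (2) and the Sudakov–Fernique inequality, $\sup_{\tilde\rho}|H_S|$ has mean at most $Ck$ under $\mathbb P_S$. Also $\sup|H_S^\perp|\le\sup|H_S|+b\sum_{i\in S}|t_i|$. Gaussian concentration for both terms gives, for large $x$,
$$\mathbb P_S\big(\sup|H_S^\perp|>\delta xk/2\big)\le e^{-c\delta^2x^2k}.$$
Let $B_S$ be the intersection of this event with $\{S\subset J\}$. By independence, $\mathbb P_S(B_S)\le(\omega_xe^{-c\delta^2x^2})^k$.

Now $\binom Nk\le(e^{1+Lx}/\omega_x)^k$ and $\omega_x^{-1/x}\le e^{Cx}$. So (5) gives, for large $x$,
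$$\sum_{|S|=k}\mathbb P(B_S)\le\exp\big(k[(L+C)x-c\delta^2x^2/2]\big)\le e^{-k}.$$
Summing over $k$, w.o.p. no $B_S$ occurs.

Finally, suppose $S\subset J$ and $B_S$ fails. By (2), the left side of (4) is at most $\delta xk/2+bk(1+Cx\sqrt{\omega_x})$. This is at most $\delta xk$ for large $x$. ∎

For a compact convex set $Q$, write $M_Q(w)=\max_{\tau\in Q}w\cdot\tau$.

**Proposition 6.** *For every field readout $w$ and every $\eta>0$, there is a $K$-valued spin readout $y$ such that w.o.p. $w\cdot y\ge M_K(w)-\eta$.*

*Proof.* By homogeneity and the boundedness of probes, we may assume $w=\psi(\rho)^\top a$ with $|a|=1$. It suffices to obtain the error $2\eta$.

Let $k=\lceil N\omega_xe^{-C_0x}\rceil$. Let $S$ consist of the first $k$ elements of $J$, or $S=\{1,\dots,k\}$ if $|J|<k$. Put
$$y=\frac1k\sum_{i\in S}\rho_i.\tag{6}$$
This is a $K$-valued spin readout, since $u=\sqrt N\,\mathbf 1_S/k$ is a probe.

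Apply Lemma 5 with $L=C_0$ and $\delta=b\eta/8$. Condition on the disorder, on $\beta$ and $\sigma$, and on the spins of $\rho$ outside $S$. These data determine $w_S$ and whether (4) holds for $S$. The remaining spins have law proportional to $e^{\widehat{\beta H_S}}dP_1^{\otimes S}$.

By compactness of the support,
$$\inf_{|v|\le1}P_1\big(v\cdot\tau\ge M_K(v)-\eta/2\big)=:c_\eta>0.$$
So, when (4) holds, the conditional probability that $w_S\cdot y\le M_K(w_S)-\eta$ is at most
$$c_\eta^{-k}\exp(-\beta bxk\eta/2+2\beta\delta xk+Ck).$$
For large $x$ this is at most $e^{-k}$, and also $|w-w_S|\le\eta/2$. ∎

## 4. Functions of the overlap as linear functionals

Let $\operatorname{pr}_Q$ be the Euclidean projection onto $Q$. The next lemma is the Frank–Wolfe algorithm [FW].

**Lemma 7.** *Let $E$ be an event, $Q$ a compact convex subset of a Euclidean unit ball, and $\mathcal Y$ a linear space of quantities, each bounded uniformly in $N$. Suppose that for all $w\in\mathcal Y$ and $\eta>0$, some $Q$-valued $y\in\mathcal Y$ satisfies $w\cdot y\ge M_Q(w)-\eta$ on $E$, w.o.p. Then for all $w\in\mathcal Y$ and $\eta>0$, some $Q$-valued $y\in\mathcal Y$ satisfies $|y-\operatorname{pr}_Qw|\le\eta$ on $E$, w.o.p.*

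*Proof.* Fix $\lambda\in(0,1)$ and a $Q$-valued $y_0\in\mathcal Y$. Given $y_j$, apply the hypothesis to $w-y_j$ with error $\lambda$ to obtain $z_j$. Put $y_{j+1}=(1-\lambda)y_j+\lambda z_j$.

Let $d_j=\frac12|w-y_j|^2-\frac12|w-\operatorname{pr}_Qw|^2$. On $E$, w.o.p.,
$$(w-y_j)\cdot(z_j-y_j)\ge(w-y_j)\cdot(\operatorname{pr}_Qw-y_j)-\lambda\ge d_j-\lambda.$$
Hence $d_{j+1}\le(1-\lambda)d_j+3\lambda^2$. After a number of steps independent of $N$, we have $\frac12|y_j-\operatorname{pr}_Qw|^2\le d_j\le4\lambda$. ∎

When $Q=[-1,1]$, the lemma has the following consequence.

**(★)** *The bounded quantities that $\mathcal Y$ approximates to every accuracy on $E$, w.o.p., form a linear space closed under odd continuous functions and under products of three factors. If such a quantity is bounded by $M$, its approximants can be chosen bounded by $M$ everywhere.*

Indeed, the functions $t\mapsto\operatorname{pr}_{[-1,1]}(\lambda t)$ span the odd piecewise linear functions on any bounded interval. Triple products follow by polarizing $t^3$. For the last assertion, apply the lemma once more after dividing by $M$.

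We call a bounded quantity *readable on $E$* if spin readouts approximate it in this sense. We call a continuous function $f$ *representable* if for every $\eta>0$ there is a probe $V$ such that w.o.p.
$$|V\cdot\phi(\rho)-f(R)|\le\eta.$$
The matrix $R$ lies in the compact set $\mathcal X=\operatorname{conv}\{\tau\tau'^\top:\tau,\tau'\in K\}$. The representable functions form a closed subspace of $C(\mathcal X)$.

**Proposition 8.** *In cases (a)–(d), every continuous invariant $f$ with $f(0)=0$ is representable. In case (e), let $\mathsf j$ be the Minkowski functional of $K$. Then, for every continuous $\chi$ and all $v_1,\dots,v_n\in\mathbb R^D$, the function*
$$f(A)=\chi\big(\mathsf j(Av_1),\dots,\mathsf j(Av_n)\big)\,|A|^2\tag{7}$$
*is representable.*

*Proof in case (a).* Let $\mathcal Y$ be the span of the coordinates of spin readouts. Choose $v$ with $M_K(v)+M_K(-v)=1$. For $z\in\mathcal Y$, apply Proposition 6 to the field readouts $\pm zv$ to obtain $y_\pm$. Then $v\cdot(y_+-y_-)$ belongs to $\mathcal Y$ and lies in $[-1,1]$, and its product with $z$ is at least $|z|-2\eta$ w.o.p.

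So (★) applies, and $\mathcal Y$ approximates every odd monomial in the entries of $R$. Since $zR_{jk}=(ze_j)\cdot(Re_k)$, (3) shows that every nonconstant even monomial is representable. The Weierstrass theorem finishes this case.

*Proof in case (d).* Fix $\delta>0$ and let $E=\{|R|\ge\delta\}$. We check the hypothesis of Lemma 7 for the space of spin readouts, with $Q=[-1,1]$. Let $w$ be a spin readout.

- If $p$ is even, apply Proposition 6 to $w^{p-1}$.
- If $p$ is odd, first apply it to $R^{p-1}$. This gives a spin readout $y_*$ arbitrarily close to $1$ on $E$. Then apply it to $wy_*^{p-2}$.

By (★), all odd continuous functions of $R$ are readable on $E$. If the constant $1$ is readable, then so are all polynomials, and hence all continuous functions of $R$. We have just seen that $1$ is readable when $p$ is odd.

The constant $1$ is also readable when $h\ne0$. Let $Z(h)=\sum_\sigma e^{H(\sigma)+h\sum_i\sigma_i}$, and switch on the field one site at a time. Just before site $i$ is treated, its magnetization $m_i$ has a symmetric law, because the law of $H$ is invariant under flipping that coordinate. So $\mathbb E\log Z$ increases by
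$$\mathbb E\log(\cosh h+m_i\sinh h)=\tfrac12\mathbb E\log\big(1+(1-m_i^2)\sinh^2h\big)\ge\mathbb E(1-m_i^2)\log\cosh h.$$
Lemma 4 with $X=H_{\{i\}}$ and $B=\{\sigma_i^1\ne\sigma_i^2\}$ gives $\mathbb E(1-m_i^2)\ge e^{-C}$. Thus $\mathbb E\log(Z(h)/Z(0))\ge cN$. The Gibbs mass of $\{h\sum_i\rho_i\le cN/2\}$ is at most $e^{cN/2}Z(0)/Z(h)$. By Gaussian concentration, the spin readout $hN^{-1}\sum_i\rho_i$ exceeds $c/2$ w.o.p., and (★) shows that $1$ is readable.

Next, $R^{p-1}$ is a field readout, and its absolute value is at most $\delta^{p-1}$ outside $E$. By (3) and the last sentence of (★), we obtain:

**(★★)** *If a bounded quantity $z$ is readable on $\{|R|\ge\delta\}$ for every $\delta>0$, then for every $\eta>0$ some probe $V$ satisfies $|V\cdot\phi(\rho)-R^{p-1}z|\le\eta$ w.o.p.*

By approximation, we may assume that $f$ vanishes near $0$. Apply (★★) to $z=f(R)/R^{p-1}$. If $\Gamma=\{\pm1\}$, this is an odd continuous function of $R$. If $\Gamma=\{1\}$, all continuous functions of $R$ are readable.

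*Proof in cases (b), (c) and (e).* We argue by duality, as in Cybenko's approximation theorem [Cy].

Let $\mathcal L$ be the space of continuous $\Phi:\mathcal X\to\mathbb R^D$ such that $\Phi(R)$ is readable on the whole probability space. It contains the maps $A\mapsto Av$. By Proposition 6 and Lemma 7, it is stable under $\Phi\mapsto\operatorname{pr}_K\Phi$. By (3), $\Phi\cdot\Psi$ is representable for all $\Phi,\Psi\in\mathcal L$. Let $\nu$ be a finite signed measure on $\mathcal X$ that annihilates all these products. By the Hahn–Banach theorem, it suffices to show that $\int f\,d\nu=0$.

Let $\Pi$ be the orthogonal projection onto $\mathsf W=\operatorname{span}(K-K)$, and let $o=\operatorname{pr}_K0$. Thus $o=\mathbf 1/D$ in case (c), while $o=0$ and $\Pi=I$ otherwise. In each case $o$ is orthogonal to $\mathsf W$ and lies in the relative interior of $K$. Hence $\operatorname{pr}_Ky-o=\Pi y$ for small $y$, so $\Pi\mathcal L\subset\mathcal L$.

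Let $\mathcal M$ be the closure of $\Pi\mathcal L$ in $L^2(|\nu|;\mathsf W)$. It is stable under $\Phi\mapsto\operatorname{pr}_K\Phi-o$, and $\nu$ annihilates products of its elements. The Borel sets $B$ with $\mathbf 1_B\mathcal M\subset\mathcal M$ form a $\sigma$-algebra $\mathcal A$. Since $|\Pi A|^2=\sum_k|\Pi Ae_k|^2$,
$$\int\chi(A)\,|\Pi A|^2\,d\nu(A)=0\quad\text{for every bounded }\mathcal A\text{-measurable }\chi.\tag{8}$$

We claim that $\{\Phi=0\}\in\mathcal A$ for every $\Phi\in\mathcal M$. For $y\in\mathsf W$, let $K_y$ be the face of $K$ on which $y\cdot\tau$ is maximal, and let $\mathsf W_y=\operatorname{span}(K_y-K_y)$. Define
$$T_y(v)=\lim_{n\to\infty}\big[\operatorname{pr}_K(ny+v)-\operatorname{pr}_K(ny)\big]=\operatorname{pr}_{K_y}v-\operatorname{pr}_{K_y}0.$$
The limit holds because $\operatorname{pr}_K(ny+v)$ minimizes $|\tau-v|^2-2ny\cdot\tau$ over $K$. The vector $T_y(v)$ lies in $\mathsf W_y$, and its norm is at most that of the orthogonal projection of $v$ onto $\mathsf W_y$.

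For $y\ne0$ we have $\mathsf W_y\cap\mathsf W_{-y}=\{0\}$. In case (b) the faces are points, in case (c) they use disjoint sets of coordinates, and in case (e) this is the hypothesis. It follows that $(T_{-y}T_y)^nv\to0$ for $y\neq0$. On the other hand, $T_0v=v$ whenever $o+v\in K$.

By dominated convergence, $T_\Phi\Psi\in\mathcal M$ for all $\Phi,\Psi\in\mathcal M$. Iterating gives $\mathbf 1_{\{\Phi=0\}}\Psi\in\mathcal M$ for all uniformly small $\Psi\in\Pi\mathcal L$. Scaling and density prove the claim.

Apply the claim to $\operatorname{pr}_K(\lambda\Phi)-o-\lambda\Phi$, for $\lambda>0$. It shows that $\{o+\lambda\Phi\in K\}\in\mathcal A$. So the Minkowski functional of $K-o$, evaluated at any $\Phi\in\mathcal M$, is $\mathcal A$-measurable. Together with (8), this settles case (e).

In case (b), it shows that $|Av|$ is $\mathcal A$-measurable for every $v$. Hence so are $A^\top A$ and $f$. Take $\chi=f\,|A|^{-2}\mathbf 1_{\{|A|\ge1/n\}}$ in (8) and let $n\to\infty$.

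In case (c), it shows that $\min_k\Phi_k$ and $\max_k\Phi_k$ are $\mathcal A$-measurable for every $\Phi\in\mathcal M$. The projection onto the simplex is
$$(\operatorname{pr}_K(\lambda\Phi))_k=\lambda(\Phi_k-t_\lambda)_+,\qquad\text{where }\sum_k(\Phi_k-t_\lambda)_+=1/\lambda.$$
Taking the maximum over $k$ shows that $t_\lambda$ is measurable. Since $\{t_\lambda>t\}=\{\sum_k(\Phi_k-t)_+>1/\lambda\}$, the sums $\sum_k(\Phi_k-t)_+$ are measurable for all $t$. So are the power sums $\sum_k\Phi_k^n$. With $\Phi=\Pi Av$, these power sums determine the rows of $\Pi A$ up to order.

Put $m(A)=A^\top\mathbf 1$, so that $A=\Pi A+\mathbf 1m^\top/D$. The quantity $m(R)=N^{-1}\sum_i\sigma_i$ depends only on $\sigma$. So $\mathcal L$ is stable under multiplication by continuous functions of $m$. It follows that $m$ is $\mathcal A$-measurable. It also follows that $\nu$ annihilates every continuous function $\chi(m)=D\,(\chi(m)o)\cdot o$.

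The power sums and $m$ separate the $\Gamma$-orbits. By the Stone–Weierstrass theorem, all continuous invariant functions are therefore $\mathcal A$-measurable. The function $f(A)-f(\mathbf 1m^\top/D)$ vanishes where $\Pi A=0$, so (8) shows, as in case (b), that $\nu$ annihilates it. Hence $\int f\,d\nu=0$. ∎

## 5. A two-sided perturbation

**Proposition 9.** *Let $\pi$ be any minimizer of $\mathcal P$, let $f$ be continuous, and put $\bar f=\int_0^1f(\pi)$. Let $\eta>0$, and let $V$ be a probe such that, w.o.p. under $\mathbb EG^{\otimes2}$,*
$$|V(\sigma^1)\cdot\phi(\sigma^2)-f(R_{2,1})|\le\eta.\tag{9}$$
*Fix $\ell$ large enough, write $g=g^\ell$ and $s=b_\ell^2$, and set*
$$\mathcal O(\sigma)=\frac{g\cdot V(\sigma)}{\sqrt{sN}}-V(\sigma)\cdot\phi(\sigma).$$
*Then, with probability tending to one, $G(|\mathcal O+\bar f|>4\eta)\le e^{-cN}$.*

*Proof.* Choose $\ell$ beyond the layers used by $V$. Write $H=H'+\sqrt{sN}\,g\cdot\phi$. The field $H'$ is the Hamiltonian of $\xi-s\xi_*$, which is a mixture convex on $\mathbf S_+^D$. Let $\mathbb E'$ denote expectation conditional on $H^0$ and on all layers other than $\ell$. Under $\mathbb E'$, both $H'$ and $V$ are deterministic.

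Put $\phi_\varepsilon=\phi+\varepsilon V$, where $\varepsilon$ has either sign and $|\varepsilon|\sup|V|\le1$. We apply Guerra's interpolation [G] to this one layer. With $q=s\nabla\xi_*\circ\pi$ and $W$ as in (F1), let
$$X_t=\sqrt{tsN}\,g\cdot\phi_\varepsilon(\sigma)+\sqrt{1-t}\,W(\sigma,\alpha),\qquad\Lambda(t)=\frac1N\mathbb E'\log\iint e^{\widehat{H'}+\widehat X_t}dP_N\,d\mathfrak R.$$
The variance in $\widehat X_t$ is computed under $\mathbb E'$. In case (d) with $p$ odd, we also add the independent field $Y_N$ of (F5) to the exponent. This changes $\Lambda$ by $o(1)$, uniformly.

Write $\langle\cdot\rangle_t$ for the corresponding Gibbs average. Put $\pi_{12}=\pi(\alpha^1\wedge\alpha^2)$ and
$$\Delta(A,A')=\xi_*(A)-\xi_*(A')-\nabla\xi_*(A')\cdot(A-A').$$
In Gaussian integration by parts, the corrections cancel the one-replica terms. Using (F3), we get
$$\Lambda'(t)=\frac s2\int_0^1\theta_{\xi_*}(\pi)-s\,\mathbb E'\Big\langle\frac12\Delta(R_{2,1},\pi_{12})+\varepsilon V(\sigma^1)\cdot\phi(\sigma^2)+\frac{\varepsilon^2}2V(\sigma^1)\cdot V(\sigma^2)\Big\rangle_t.\tag{10}$$
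The last term has nonnegative Gibbs average, so it can be dropped in an upper bound.

*The estimate (9) survives the interpolation.* Let $B$ be the set of pairs that violate (9). Then $\mathbb EG^{\otimes2}(B)\le e^{-c_1N}$, where $c_1$ does not depend on $\ell$, and $B$ is deterministic under $\mathbb E'$. Apply the lower bound of Lemma 4 to remove layer $\ell$. Then apply the upper bound to add $X_t$, whose variance is at most $CsN$, together with $Y_N$ if present. Uniformly in $t$ and $\varepsilon$, this gives
$$\mathbb E\langle\mathbf 1_B\rangle_t\le e^{CsN+o(N)-c_1N},$$
with $C$ independent of $\ell$. We fix $\ell$ so large that $Cs<c_1$.

*The term $\Delta$ absorbs the perturbation.* We have $\Delta(A,A')>0$ for $A\neq A'$. In case (d) with $p$ odd, this holds for $A,A'\ge0$. By compactness, for all sufficiently small $|\varepsilon|$,
$$\tfrac12\Delta(A,A')+\varepsilon f(A)\ge\varepsilon f(A')-|\varepsilon|\eta\tag{11}$$
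for $A\in\mathcal X$ and $A'$ in the range of $\pi$. For odd $p$ this requires $A\ge0$. There the deficit in (11) is a continuous function vanishing for $A\ge0$, so its average is $o(1)$ by (F5).

Combining (9), (10), (11) and (F3), we obtain
$$\Lambda(1)\le\Lambda(0)+\frac s2\int_0^1\theta_{\xi_*}(\pi)-s\varepsilon\bar f+2s|\varepsilon|\eta+o_P(1),$$
where $o_P(1)$ tends to zero in probability.

The quantity $\Lambda(0)$ does not involve $V$. Gaussian concentration in $H'$ and (F1) give
$$\Lambda(0)\le\mathcal P(\pi)-\frac s2\int_0^1\theta_{\xi_*}(\pi)+o_P(1).$$
At $t=1$, expand $|\phi_\varepsilon|^2$ and use conditional Gaussian concentration in $g$:
$$\Lambda(1)=\frac1N\log\int\exp\Big(\widehat H+sN\varepsilon\,\mathcal O-\frac{sN\varepsilon^2}2|V|^2\Big)dP_N+o_P(1).$$
Since $\pi$ is a minimizer, $N^{-1}\log Z=\mathcal P(\pi)+o_P(1)$. Therefore, for small $\varepsilon$ of either sign,
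$$\frac1N\log\big\langle e^{sN\varepsilon(\mathcal O+\bar f)}\big\rangle\le3s|\varepsilon|\eta+o_P(1).$$
Markov's inequality completes the proof. ∎

### Proof of Theorem 1

Let $\pi$ be any minimizer and $f$ any representable function. Given $\eta>0$, take $V$ and $\mathcal O$ as in Proposition 9.

From now on, let $\langle\cdot\rangle$ refer to the reference measure $\nu_N$, which may be $P_N$. With probability tending to one, this Gibbs measure is at most $e^{o(N)}G$. So both (9) and $|\mathcal O+\bar f|\le4\eta$ hold with probability tending to one under $\mathbb E\langle\cdot\rangle$. Integrating by parts twice in $g$ gives $\mathbb E\langle(g\cdot V)^2\rangle\le CN$, so $\mathbb E\langle\mathcal O^2\rangle\le C$. Hence
$$\limsup_N\mathbb E\langle|\mathcal O+\bar f|\rangle\le4\eta.\tag{12}$$

Since $V$ does not depend on $g$, one integration by parts gives
$$\mathbb E\langle F\,\mathcal O(\sigma^1)\rangle=\mathbb E\Big\langle F\;V(\sigma^1)\cdot\Big(\sum_{l=2}^n\phi(\sigma^l)-n\phi(\sigma^{n+1})\Big)\Big\rangle.$$
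Insert (9) and (12), and let $N\to\infty$ and then $\eta\to0$. This proves (1) for every representable $f$ and every minimizer $\pi$. The identity is trivial for constant $f$, so Proposition 8 gives statement 1.

*Uniqueness.* With $n=1$ and $F=1$, identity (1) reads
$$\mathbb E\langle f(R_{2,1})\rangle\to\int_0^1f(\pi).\tag{13}$$
The left side does not depend on the choice of minimizer. Let $U$ be uniform on $[0,1]$. In cases (a)–(d), taking for $f$ the continuous functions of $(A^\top A)^{1/2}$ shows that $\pi(U)$ has the same law for all minimizers.

In case (e), the functions $A\mapsto\mathsf j(Av)$ separate the points of $\mathbf S^D_+$. Indeed, suppose they all agree at $A$ and $A'$. Then $A$ and $A'$ have the same kernel. Its orthogonal complement has a basis of vectors $v$ with $A'v=\lambda Av$ and $\lambda>0$, and homogeneity of $\mathsf j$ forces $\lambda=1$. By (7), (13) and the Stone–Weierstrass theorem, the law of $\pi(U)$ is determined away from $0$, and hence everywhere.

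For each $v$, the increasing function $v\cdot\pi v$ is determined almost everywhere by its law. So the minimizer, which exists by (F2), is unique.

*The array.* Consider a subsequential limit of the overlap array. The array $Q_{l,l'}=|R_{l,l'}|^2$ is positive semidefinite, being a limit of Gram matrices of the matrices $(\sigma^l)^\top\sigma^l/N$. By (1) and (13), it satisfies the Ghirlanda–Guerra identities, and $Q_{1,2}$ has the law of $|\pi(U)|^2$. By (F4), its off-diagonal part has the law of $(|\pi(\alpha^l\wedge\alpha^{l'})|^2)_{l\neq l'}$.

The closure $\Sigma$ of the range of $\pi$ is compact and totally ordered. The map $A\mapsto|A|^2$ is injective on $\Sigma$, since $0\preceq A\preceq A'$ implies $|A'|^2-|A|^2\ge|A'-A|^2$. Thus every continuous invariant $f$ equals $\tilde f(|A|^2)$ on $\Gamma\Sigma$, for some continuous $\tilde f$. Applying (13) to $\operatorname{dist}(\cdot,\Gamma\Sigma)$ shows that $R_{l,l'}\in\Gamma\Sigma$ almost surely for $l\neq l'$. Hence $f(R_{l,l'})=\tilde f(Q_{l,l'})$, which proves statement 2. ∎

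## 6. Proof of Corollary 2

(1) We have $\mathcal P(\gamma\pi\gamma^\top)=\mathcal P(\pi)$ for $\gamma\in\Gamma$. By uniqueness, $\pi$ commutes with $\Gamma$. In case (c), the identity $\mathbf 1\cdot R_{2,1}\mathbf 1=1$ and (13) also give $\mathbf 1\cdot\pi\mathbf 1=1$. These facts give the stated forms of $\pi$.

The measure $G$ is $\Gamma$-invariant. So a continuous test function of $R_{2,1}$ may be replaced by its average over $\Gamma$, to which (13) applies.

(2) Let $\nu_N$ be $P_N$ restricted to balanced configurations. On these the correction is constant. By (F2) and symmetry, $R_{1,1}\to I/D$ under $G$. So, for each $\delta>0$, most of the mass of $G$ lies within Hamming distance $\delta N$ of the balanced set.

Map each such configuration to a nearest balanced one. This map is at most $e^{C\delta\log(1/\delta)N}$-to-one for small $\delta$. By (2) and a union bound, with high probability it changes $\widehat H$ by at most $C\sqrt\delta\,N$, uniformly. Letting $\delta\to0$ shows that $\nu_N$ has the free energy required in Theorem 1. It is also $\Gamma$-invariant, so the argument for part 1 applies.

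(3) Put $X=\nabla\xi(z)/2$. Since $z$ is a maximizer and $\mathsf p^*$ is convex, $X\in\partial\mathsf p^*(z)$. Thus $z=\nabla\mathsf p(X)$ and $\mathsf p(X)=X\cdot z-\mathsf p^*(z)$.

Let $B_N=\{|R_{1,1}-z|\le\delta_N\}$, where $\delta_N\to0$ slowly. By (F2), $B_N$ carries the corrected Gibbs measure tilted by $X$. On $B_N$,
$$H(\sigma)=\widehat H(\sigma)+X\cdot\sigma\sigma^\top+N\big(\tfrac12\xi(z)-X\cdot z\big)+o(N).$$
So the uncorrected measure conditioned on $B_N$ is covered by the last sentence of Theorem 1, applied to the tilted spin distribution. The uncorrected free energy of $B_N$ is $\frac12\xi(z)-\mathsf p^*(z)$.

For each $z'\ne z$, uniqueness of the maximizer provides $X'$ with
$$\mathsf p(X')-X'\cdot z'+\tfrac12\xi(z')<\tfrac12\xi(z)-\mathsf p^*(z).$$
Up to an arbitrarily small error, the left side bounds the uncorrected free energy of the configurations with self-overlap near $z'$. By compactness and concentration, $B_N$ has uncorrected Gibbs mass tending to one if $\delta_N\to0$ slowly enough. ∎

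## 7. Temperature chaos

After rescaling $\xi$, we may take the two inverse temperatures to be $1$ and $\beta'\ne1$. We use Sections 2–4 with $h=0$ and $\mathcal T=\{1,\beta'\}=\{\beta_-<\beta_+\}$. The key point is that a probe can detect the temperature of $\rho$, by counting the spins that point against a large field.

**Lemma 10.** *For every $\delta_0>0$, the quantity $\mathbf 1_{\{\beta=\beta_-\}}\operatorname{sign}R$ is readable on $E=\{|R|\ge\delta_0\}$.*

*Proof.* Put $\varsigma=\operatorname{sign}R$ and $\zeta=\frac14\min(\beta_-,\beta_+-\beta_-)$. By (★), $\varsigma$ is readable on $E$. If $y_0$ approximates it, then so does the field readout $y_0^{p-1}$ for even $p$, or $y_0y_*^{p-2}$ for odd $p$. Hence there are a constant $C_1\ge1$ and a probe $\tilde a$ with $|\tilde a|\le C_1$ such that, w.o.p. on $E$,
$$|\psi(\rho)^\top\tilde a-\varsigma|\le\zeta/(6\beta_+).\tag{14}$$
Let $a=\tilde a/|\tilde a|$, taking any unit vector if $\tilde a=0$. Let $r=\min(2,1/|\tilde a|)\in[1/C_1,2]$. When (14) holds, $r=1/|\tilde a|$.

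Apply Lemma 5 to $a$, with $\delta=\zeta b/(6\beta_+C_1)$, $L=C_0+8b\beta_+$ and $x$ large. Define $k$, $S$ and $y$ as in (6). Let $n_-$ be the number of $i\in S$ with $\rho_i=-\varsigma$, so that $y=\varsigma(1-2n_-/k)$ on $E$.

Fix the disorder, $\sigma$ and $\beta$, with $|J|\ge k$. Call $\rho$ *good* if $E$, (14) and the conclusion of Lemma 5(2) all hold. Take a good $\rho$ and a set $T\subset S$ of size $j\ge ke^{-8b\beta_+x}$. Compare the two configurations obtained from $\rho$ by setting all spins in $T$ to $\varsigma$, or all to $-\varsigma$. By (4) and (14), the ratio of their $G_\beta$-weights lies between
$$e^{(2\beta-\zeta)brxj}\quad\text{and}\quad e^{(2\beta+\zeta)brxj}.\tag{15}$$

*Upper bound on $n_-$.* Let $j=\lceil ke^{-2(\beta-\zeta)brx}\rceil$. If $n_-\ge j$, then $\rho=-\varsigma$ on some $T\subset S$ of size $j$. Flipping the spins in a given $T$ is injective. Summing over $T$ and $\varsigma$ and using (15),
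$$G_\beta(\rho\text{ good},\ n_-\ge j)\le2\binom kje^{-(2\beta-\zeta)brxj}\le2\big(e^{1-\zeta brx}\big)^j.$$

*Lower bound on $n_-$.* Now let $j=\lceil ke^{-2(\beta+\zeta)brx}\rceil$. If $n_-<j$, there are at least $\binom{k-j}j$ sets $T\subset S$ of size $j$ on which $\rho=\varsigma$. Flipping one of them leaves fewer than $2j$ spins of $S$ equal to $-\varsigma$. So, for fixed $\varsigma$, each resulting configuration arises from at most $4^j$ pairs $(\rho,T)$. By (15),
$$G_\beta(\rho\text{ good},\ n_-<j)\le2\cdot4^j\binom{k-j}j^{-1}e^{(2\beta+\zeta)brxj}\le2\big(16e^{-\zeta brx}\big)^j.$$

For large fixed $x$, both bounds are exponentially small in $N$. Hence, w.o.p. on $E$,
$$e^{-2(\beta+\zeta)brx}\le n_-/k\le e^{-2(\beta-\zeta)brx}.$$
The quantity $z=e^{(\beta_-+\beta_+)brx}(\varsigma-y)$ is readable on $E$, because the prefactor is a scalar probe. If $\beta=\beta_-$, the last display gives $\varsigma z\ge2$. If $\beta=\beta_+$, it gives $|z|\le2e^{-2\zeta bx/C_1}$. By (★), $\operatorname{pr}_{[-1,1]}z$ is readable on $E$. Since $x$ can be taken arbitrarily large, the lemma follows. ∎

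### Proof of Theorem 3

Fix $\eta>0$. Choose an even continuous $f$ that vanishes near $0$ and is within $\eta/2$ of $t^2$ on $[-1,1]$. By Lemma 10 and the triple products in (★), the quantity $\mathbf 1_{\{\beta=\beta_-\}}f(R)/R^{p-1}$ is readable on every set $\{|R|\ge\delta_0\}$. Subtracting it from $f(R)/R^{p-1}$ gives the same for $\beta_+$. By (★★), there is a probe $V$ such that w.o.p.
$$\big|V\cdot\phi(\rho)-\mathbf 1_{\{\beta=\beta'\}}R^2\big|\le\eta.\tag{16}$$
In particular, Proposition 9 applies to $V$ and the zero function. By (12), $\limsup_N\mathbb E\langle|\mathcal O|\rangle\le4\eta$.

Now let $\langle\cdot\rangle$ average over independent samples $\sigma^l$ from $G$ and $\rho^l$ from $G_{\beta'}$. Put $R_l=\sigma^1\cdot\rho^l/N$. We integrate by parts in the coupled system, as in [CP]:
$$\mathbb E\langle R_1^2\,\mathcal O(\sigma^1)\rangle=\mathbb E\big\langle R_1^2\;V(\sigma^1)\cdot\big(-\phi(\sigma^2)+\beta'\phi(\rho^1)-\beta'\phi(\rho^2)\big)\big\rangle.$$
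By (16), and since $\eta$ is arbitrary, $\mathbb E\langle R_1^2(R_1^2-R_2^2)\rangle\to0$. Equivalently,
$$\mathbb E\langle(R_1^2-R_2^2)^2\rangle\to0.\tag{17}$$

Fix $k\ge2$, and let $\pi'$ be the Parisi path at inverse temperature $\beta'$. By (F6), $\pi'(u)<1/k$ for some $u\in(0,1)$. The relation $\alpha^l\wedge\alpha^{l'}>u$ splits an infinite sample from $\mathfrak R$ into infinitely many classes almost surely, since the classes have Poisson–Dirichlet weights.

Apply Theorem 1 to $G_{\beta'}$. It gives an $n$ such that, for large $N$ and with probability at least $1-1/k$, some $k$ of $\rho^1,\dots,\rho^n$ have pairwise overlaps smaller than $1/k$ in absolute value. The overlap matrix of these $k$ configurations has operator norm at most $2$. So the corresponding $R_l^2$ sum to at most $2$, and $\min_{l\le n}R_l^2\le2/k$.

By (17), $\limsup_N\mathbb E\langle R_1^2\rangle\le3/k$. Letting $k\to\infty$ proves the theorem. ∎
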